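\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\w}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\qa}{\mathsf{a}}
\newcommand{\qb}{\mathsf{b}}
\newcommand{\qc}{\mathsf{c}}
\newcommand{\qk}{\mathsf{k}}
\newcommand{\qm}{\mathsf{m}}
\newcommand{\qr}{\mathsf{r}}
\newcommand{\qs}{\mathsf{s}}
\newcommand{\qt}{\mathsf{t}}
\newcommand{\qu}{\mathsf{u}}

\title[A semigroup of two-row words]{A semigroup of two-row words that simulates its own relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a short proof of the theorem of I.~A.~Ivanov-Pogodaev and A.~Ya.~Kanel-Belov that some infinite finitely presented semigroup satisfies $x^9=0$. Our semigroup satisfies the stronger identity $x^2=0$.

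Its elements are represented by words with two rows, and its defining relations are explicit and have length at most two. Any word can be written into the lower row of a word twice as long. We show that one of these two words is zero exactly when the other is.

Doubling the length produces infinitely many nonzero elements. Halving the period reduces every square to zero.
\end{abstract}

\maketitle

Keywords: finitely presented semigroups, nilsemigroups, self-simulation.

UDC: 512.53 \quad MSC: 20M05

\tableofcontents

\section{Introduction}

L.~N.~Shevrin and M.~V.~Sapir asked whether a finitely presented nilsemigroup can be infinite. Ivanov-Pogodaev and Kanel-Belov \cite{complex,coloring,paths} constructed an example with the identity $x^9=0$. We prove the following

\medskip
{\bf Theorem.} {\it There is an infinite finitely presented semigroup with zero in which $x^2=0$, and hence $x^9=0$, for every element $x$.}
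\medskip

Section~\ref{earlier} describes the earlier constructions and what we share with them. The whole proof is in Section~\ref{canonic} and uses no outside results.

\section{Content of the earlier works}\label{earlier}

The original proof takes three papers. In \cite{complex} a family of square complexes is built in which every long geodesic can be moved far by local changes. In \cite{coloring} the complexes are coloured, and a case analysis shows that the colours along two sides of a square determine those along the other two. In \cite{paths} words are treated as codes of paths and reduced to a canonical form, which shows that ninth powers vanish. A finitely presented semigroup with an infinite ideal in which squares vanish is constructed in \cite{ideal}. The view of a word as a chain of interacting finite automata, which we adopt, is discussed in \cite{complex}.

The closest work in method is the preprint \cite{openai}. It constructs an infinite-dimensional finitely presented nil algebra with relations of the forms $U=V$ and $U=0$, where $U,V$ are words. The same relations therefore define an infinite nilsemigroup, although the nil property is stated there with an exponent depending on the element. That construction uses a hierarchy of growing alphabets, each simulating the next. Its relations implement a verifier of computations and are obtained from a fixed-point theorem for programs. This method of self-simulation goes back to G\'acs \cite{gacs} for cellular automata and to Durand, Romashchenko and Shen \cite{drs} for tilings.

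Our proof shares its general plan with \cite{openai}. An encoding preserves both zero and nonzero words, cells are locked while a relation is simulated on them, and a nonzero word equals a code apart from short end pieces. The descent on the period is the classical argument for repetition-free words, going back to Thue \cite{thue}.

What is new is a direct way to make a presentation simulate itself, using four instructions and an encoding that only doubles the length. It needs no complexes, Turing machines or fixed-point theorem, and it gives the exponent $2$.

\section{Reduction to canonical form}\label{canonic}

A word will have an upper row, which controls the transformations, and a lower row, which stores another word of half the length. Two categories of relations do the bookkeeping. A third category lets \emph{instructions} in the upper row act on the stored word: they exchange two stored symbols, or apply a relation of the first two categories to them. No further instruction is needed to simulate the third category, because a stored instruction can be lifted into the upper row and executed there.

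\subsection{The alphabet and the defining relations}

There are four \emph{instructions} $\qs,\qs',\qt,\qu$, and $\omega,\omega'$ always denote instructions. There are $19$ \emph{states}: the four instructions, three states $\qr,\qk,\qm$, and twelve states $\qa_\omega,\qb_\omega,\qc_\omega$.

A \emph{symbol} is a pair consisting of an \emph{index} in $\mathbb Z/14\mathbb Z$ and a state. We denote symbols by $e,f,x,y,z$. A \emph{letter} is a column of two symbols, so a word has an upper and a lower row. The index and the state of a column are those of its upper symbol, and a column is \emph{even} or \emph{odd} according to its index. In formulas we often write only the state of an upper symbol. The omitted index is then the same on both sides of the equality.

\begin{definition}
A \emph{block} is a word whose columns have consecutive indices $i,i+1,\dots$ and whose sequence of states is one of
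\begin{equation}\label{forms}
\qr,\qquad \qa_\omega,\qquad \qb_\omega\,\qs,\qquad \qb_\omega\,\qs',\qquad
\qk\,\qc_\omega,\qquad \qk\,\qm\,\omega,\qquad \qk\,\qu ,
\end{equation}
subject to two parity conditions. Call the second column the \emph{pivot}; if there is only one column, it is the pivot. In the five forms involving $\omega$, an odd pivot is allowed only when $\omega=\qt$. In the form $\qk\,\qu$ the pivot must be odd. The lower row is arbitrary.

Blocks of the last two forms are \emph{working blocks}. A word is \emph{regular} if it is a product of blocks and all its columns have consecutive indices. A pair of symbols $xz$ is \emph{forbidden} if it is not a subword of the upper row of any regular word.
\end{definition}

In a regular word, blocks begin exactly at the \emph{opening} states $\qr,\qa_\omega,\qb_\omega,\qk$ and end exactly at the \emph{closing} states $\qr,\qa_\omega,\qc_\omega,\omega$. In particular, the division into blocks is unique.

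A \emph{move} $xz\leftrightarrow x'z'$ takes two symbols with indices $i,i+1$, keeps the indices, and changes the states in one of the following ways:
\begin{equation}\label{moves}
\qr\,\qa_\omega\leftrightarrow\qb_\omega\,\qs,\qquad
\qb_\omega\,\qs'\leftrightarrow\qk\,\qc_\omega,\qquad
\qc_\omega\,\qr\leftrightarrow\qm\,\omega,\qquad
\qr\,\qr\leftrightarrow\qk\,\qu .
\end{equation}
The last move is allowed only for even $i$.

We also use the notation $y^\omega$ for a lower symbol, with a meaning that depends on the parity of its column. In an even column, $y^\omega$ is the symbol with the index of $y$ and the state $\omega$. In an odd column only $\omega=\qt$ is allowed, and $y^{\qt}=y$.

Let $S$ be the semigroup with zero generated by the letters, subject to the following relations. They are imposed for all values of the symbols and of the omitted indices.

\medskip
{\bf Category 1} (lifting an instruction):
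\[
\w{\qa_\omega\\ y}=\w{\qr\\ y^\omega},\qquad\text{where $\omega=\qt$ if the column is odd.}
\]

{\bf Category 2} (changing and checking the upper row):
\[
\w{x&z\\ e&f}=\w{x'&z'\\ e&f}\ \text{ if } xz\leftrightarrow x'z',\qquad
\w{x&z\\ e&f}=0\ \text{ if $xz$ is forbidden.}
\]

{\bf Category 3} (executing an instruction):
\begin{gather*}
\w{e&\qs\\ x&z}=\w{e&\qs'\\ z&x},\\
\w{e&\qt\\ x&z}=\w{e&\qt\\ x'&z'}\ \text{ if } xz\leftrightarrow x'z',\qquad
\w{e&\qt\\ x&z}=0\ \text{ if $xz$ is forbidden,}\\
\w{e&\qu\\ x&z}=\w{e&\qu\\ x'&z'}\ \text{ if } \w{x\\ z}=\w{x'\\ z'}\text{ is a relation of Category 1.}
\end{gather*}

Relations with right side $0$ are called \emph{monomial}. An application of any other relation to a subword, in either direction, is a \emph{step}. Steps preserve the length of a word and the indices of its columns. A word is zero in $S$ if and only if some sequence of steps takes it to a word containing the left side of a monomial relation. Two nonzero words are equal in $S$ if and only if they are joined by steps.

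\medskip
{\bf Size of the presentation.} There are $14\cdot19=266$ symbols and $266^2=70756$ letters, compared with the bound $7\cdot10^{36}$ in \cite{paths}. The relations have length at most two, so there are finitely many. To get an ordinary finite semigroup presentation, add a generator $0$ and the relations $0g=g0=0$ for all generators $g$.

\subsection{Properties of regular words}

\begin{lemma}[On division into blocks]\label{division}
Suppose that a word of length at least $5$ has no forbidden pair in its upper row. Then deleting at most two columns from each end makes it regular.
\end{lemma}

\begin{proof}
Each pair of adjacent upper symbols occurs in a regular word. So the indices are consecutive, and by \eqref{forms}:
\begin{itemize}
\item a closing state is followed by an opening state;
\item $\qb_\omega$ is followed by $\qs$ or $\qs'$;
\item $\qk$ is followed by some $\qc_\omega$, by $\qm$ or by $\qu$;
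\item $\qm$ is followed by an instruction.
\end{itemize}
The only state that is neither opening nor closing is $\qm$, so one of the first three states is opening. From there on the states spell out forms from \eqref{forms}, followed possibly by an unfinished form of length at most two.

Each parity condition concerns either a single symbol with state $\qa_\omega$, $\qb_\omega$ or $\qc_\omega$, or an adjacent pair with states $\qm\,\omega$ or $\qk\,\qu$. It holds because this symbol or pair also occurs in the upper row of a regular word.
\end{proof}

\begin{definition}
The \emph{content} of a block is given by the following table, in which $y^\omega$ is taken with the parity of the pivot.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c|c|c|c|c}
\text{states}&\qr&\qa_\omega&\qb_\omega\,\qs&\qb_\omega\,\qs'&\qk\,\qc_\omega&\qk\,\qm\,\omega&\qk\,\qu\\ \hline
\text{lower row}&y&y&x\,y&y\,x&y\,x&y\,x\,z&x\,z\\ \hline
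\text{content}&y&y^\omega&x\,y^\omega&x\,y^\omega&x\,y^\omega&x\,y^\omega z&x\,z
\end{array}
\]
The \emph{canonical form} $\overline W$ of a regular word $W$ is obtained by replacing the lower row of each block by its content, and the state of each column by $\qr$.
\end{definition}

\begin{lemma}[On the canonical form]\label{form}
Let $W$ be a regular word.

1. $W=\overline W$ in $S$.

2. Every step takes $W$ to a regular word $W'$. Moreover $\overline{W'}$ and $\overline W$ are the same word, unless the step is of Category 3 and takes place inside a working block.
\end{lemma}

\begin{proof}
1. Let $\omega$ be any instruction if the middle column below is even, and let $\omega=\qt$ if it is odd. Relations of Categories $1,2,3,2,2$, in this order, give
\begin{equation}\label{chain}
\begin{split}
\w{\qr&\qr&\qr\\ x&y^\omega&z}
&=\w{\qr&\qa_\omega&\qr\\ x&y&z}
=\w{\qb_\omega&\qs&\qr\\ x&y&z}
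=\w{\qb_\omega&\qs'&\qr\\ y&x&z}\\
&=\w{\qk&\qc_\omega&\qr\\ y&x&z}
=\w{\qk&\qm&\omega\\ y&x&z}.
\end{split}
\end{equation}
When the first column is even, Category 2 also gives
\begin{equation}\label{short}
\w{\qr&\qr\\ x&z}=\w{\qk&\qu\\ x&z}.
\end{equation}
Every form of block appears in these chains. Reading the chain backwards takes a block to its canonical form, using only the columns of that block.

2. The states $\qr$ and $\qa_\omega$ occur in $W$ only as one-column blocks. The pairs $\qb_\omega\qs$, $\qb_\omega\qs'$, $\qk\,\qc_\omega$, $\qk\,\qu$ occur only as whole blocks. The states $\qc_\omega$ and $\qm$ occur only after $\qk$, in the same block. Hence a step of Category 1 or 2 is one of the links of \eqref{chain} or \eqref{short}, and it replaces whole blocks by whole blocks. The parity conditions are kept: Category 1 and the last move in \eqref{moves} have them built in, and the other links change neither the pivot nor $\omega$. By the table, no link changes the canonical form.

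An instruction occurs in the upper row of $W$ only at the end of a block of length two or three. So a step of Category 3 acts on the last two columns of a block. In a block $\qb_\omega\qs$ or $\qb_\omega\qs'$ it is the third link of \eqref{chain}. In a working block it changes the upper row only by interchanging $\qk\,\qm\,\qs$ and $\qk\,\qm\,\qs'$, so the result is again a working block.
\end{proof}

\subsection{Codes and periodic words}

For a word $w$ and an even index $i$ define the \emph{code} $E_i(w)$ by
\[
w=\w{x_1&\cdots&x_n\\ y_1&\cdots&y_n},\qquad
E_i(w)=\w{\qr&\qr&\cdots&\qr&\qr\\ x_1&y_1&\cdots&x_n&y_n},
\]
where the columns of $E_i(w)$ have indices $i,i+1,\dots$. Thus the even columns store the upper row of $w$, and the odd columns store its lower row. A code is regular and is its own canonical form.

\begin{lemma}[On self-simulation]\label{simulation}
A word $w$ is zero in $S$ if and only if $E_i(w)$ is zero in $S$.
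\end{lemma}

\begin{proof}
Consider a regular word $W$ with $\overline W=E_i(w)$, and a working block in $W$. There are three cases.

\smallskip
(a) The block is $\w{\qk&\qu\\ x&z}$. Its first column is even, so its content comes from a letter $\w{x\\ z}$ of $w$. Category 3 replaces $x,z$ by $x',z'$ in the block exactly when Category 1 does so in this letter.

\smallskip
(b) The block is $\w{\qk&\qm&\qt\\ y&x&z}$ with an odd pivot. Its content $x\,y\,z$ comes from a subword $\w{x&z\\ y&f}$ of $w$. Category 3 in the block and Category 2 in this subword have the same effect: they perform a move on $xz$, or give zero if $xz$ is forbidden.

\smallskip
(c) The block is $\w{\qk&\qm&\omega\\ y&x&z}$ with an even pivot. Its content $x\,y^\omega z$ comes from a subword $\w{e&y^\omega\\ x&z}$ of $w$, where $y^\omega$ has state $\omega$. The effect of Category 3 on two columns depends only on the instruction and the two lower symbols, and these are $\omega,x,z$ both in the block and in the subword. So either both give zero by a monomial relation of this category, or neither does. Likewise, a step of this category turns
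\[
\text{the block into }\w{\qk&\qm&\omega'\\ y&x'&z'}
\quad\text{exactly when one turns the subword into }\w{e&y^{\omega'}\\ x'&z'}.
\]
The new block has content $x'\,y^{\omega'}z'$, which matches the new subword.

\smallskip
In all three cases, a step $W\to W'$ of Category 3 in the block corresponds to a step $w\to w'$ with $\overline{W'}=E_i(w')$, and a monomial relation in the block corresponds to a monomial relation in $w$. Conversely, every application of a relation of Category 1, 2 or 3 to $w$ arises from case (a), (b) or (c) respectively. To obtain a suitable $W$, turn the relevant two or three columns of $E_i(w)$ into a working block by \eqref{short} or \eqref{chain}.

It follows, by Lemma~\ref{form}, that a step $w\to w'$ gives $E_i(w)=W=W'=E_i(w')$ in $S$. It also follows that $E_i(w)=0$ if $w$ contains the left side of a monomial relation. Hence $w=0$ implies $E_i(w)=0$.

Now let $E_i(w)=0$. Take steps $E_i(w)=W_0\to W_1\to\dots\to W_n$ such that $W_n$ contains the left side of a monomial relation. By induction on $j$, Lemma~\ref{form} and the correspondence above show that $W_j$ is regular and $\overline{W_j}=E_i(w_j)$ for a word $w_j$ equal to $w$ in $S$. The upper row of $W_n$ has no forbidden pair, so the monomial relation is of Category 3. It involves the instruction $\qt$, which occurs only in working blocks. By (b) or (c), $w_n=0$, and so $w=0$.
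\end{proof}

We write $|W|$ for the length of $W$. A word has \emph{period} $p\ge1$ if any two of its letters at distance $p$ coincide.

\begin{lemma}[On periodic words]\label{periodic}
If $W$ has period $p$, $|W|>p$ and $|W|\ge 2p-6$, then $W=0$ in $S$.
\end{lemma}

\begin{proof}
Take a counterexample with the least $p$. Since $W\ne0$, its upper row has no forbidden pair, so its indices are consecutive. The first and the $(p+1)$st columns coincide, so $14$ divides $p$. In particular $|W|\ge22$. By Lemma~\ref{division}, $W$ has a regular subword $V$ with $|V|\ge|W|-4$.

The word $V$ has period $p$, and the beginnings and ends of its blocks are recognized by their states. Hence two columns of $V$ at distance $p$ occupy the same place in identical blocks. Therefore $\overline V$ also has period $p$.

Delete at most one column from each end of $\overline V$, so that it begins with an even column and ends with an odd one. What remains is a code $E_i(w)$. The word $w$ has period $p'=p/2\ge7$, and
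\[
|w|\ \ge\ \frac{|W|-6}{2}\ \ge\ 2p'-6\ >\ p'.
\]
By the minimality of $p$ we have $w=0$. Then $E_i(w)=0$ by Lemma~\ref{simulation}, and $V=\overline V=0$ by Lemma~\ref{form}. Thus $W=0$, a contradiction.
\end{proof}

The main result follows from the last two lemmas.

\begin{theorem}\label{main}
The finitely presented semigroup $S$ is infinite, and $W^2=0$ in $S$ for every word $W$. In particular, $S$ satisfies $x^9=0$.
\end{theorem}

\begin{proof}
Steps preserve length and all monomial relations have length two, so a one-letter word $w_0$ is nonzero. Put $w_{n+1}=E_0(w_n)$. By Lemma~\ref{simulation} every $w_n$ is nonzero. These words have different lengths $2^n$, so they represent different elements of $S$.

The word $W^2$ has period $p=|W|$ and length $2p$. It is zero by Lemma~\ref{periodic}.
\end{proof}

\section{Further questions and considerations}

Shevrin asked for the least possible index of an infinite finitely presented nilsemigroup, that is, the least $n$ for which such a semigroup can satisfy $x^n=0$ (Question~2 in \cite{paths}). A semigroup with the identity $x=0$ has one element, so by Theorem~\ref{main} the answer is $2$.

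\medskip
{\bf Remark.} Fractional powers can be reduced to zero as well. Given $0<\varepsilon\le1$, replace $14$ by an even number $M>12/\varepsilon$. The proof of Lemma~\ref{periodic} then works with $(1+\varepsilon)p-6$ in place of $2p-6$, because $(1+\varepsilon)p'-6>p'$ for $p'\ge M/2$. In the resulting infinite semigroup, every word of period $p$ and length at least $(1+\varepsilon)p$ is zero.
\medskip

Our argument concerns single words and says nothing about their linear combinations, which are treated in \cite{openai} with the help of growing alphabets.

\medskip
{\bf Question.} {\it Can an infinite-dimensional nil algebra be given by an explicit finite presentation as short to describe as that of $S$?}

\end{document}
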